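# Cutoff for reverse juggling and for the cyclic-to-random shuffle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ayyer and Linusson found the stationary law of the multispecies reverse juggling chain. We determine when the chain reaches that law, both with and without bumping. Without bumping, this proves cutoff for a large class of position-biased random-to-top shuffles, including the top to bottom-$k$ shuffle for every $k$. We also show that, on each low Fourier level, the cyclic-to-random shuffle is a multiple of a perturbed juggling chain. We deduce that it has cutoff at $(0.1618\ldots)\,n\log n$.

## 1. Results and previous work

Write $d(t)$ for the worst-case total variation distance from stationarity, and $t_{\rm mix}(\eta)=\min\{t:d(t)\le\eta\}$. A sequence of chains has *cutoff at* $t_n$ if $t_{\rm mix}(\eta)\sim t_n$ for every $\eta\in(0,1)$.

Work on juggling chains [Wa, ABCN, Kn, AL] has concentrated on stationary laws and on special chains that become exactly stationary in finite time. We study the mixing of chains with labelled balls. These contain, or control, several classical shuffles for which cutoff was open.

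### The cyclic-to-random shuffle

At step $t$, exchange the card in position $t\bmod n$ with a uniformly chosen card, possibly itself. Aldous and Diaconis [AD] asked for the mixing time of this shuffle, and Mironov [Mi] used it to model RC4.

Mossel, Peres and Sinclair [MPS] proved that the order is $n\log n$. They found the one-card eigenvalues and stated the lower bound $(0.123+o(1))n\log n$. The best previous upper bound known to us is $(1+o(1))n\log n$ [Ga, SZ]. Cutoff is among the open problems in [LPW].

**Theorem 1.** Let $\xi=\min\{\operatorname{Re}z: z\ne0,\ e^z=1+z\}=2.0888\ldots$. The cyclic-to-random shuffle has cutoff at
$$\frac{n\log n}{2(1+\xi)}.$$

### Reverse juggling

The multispecies reverse juggling chain of [AL, §4], with distinct labels, is defined as follows. Balls $1,\dots,n$ occupy positions $1$ (the front) to $n$. Fix a *jump law* $(s_1,\dots,s_n)$ with $s_n>0$.

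Pick up the ball in position $J\sim s$ and carry it towards the front. The carried ball passes every larger ball. When it meets a smaller ball, and has $c$ smaller balls behind it, it passes with probability $\alpha_{c+1}$. Otherwise it *bumps* that ball: it takes its place, and the smaller ball is carried on. The ball that reaches the front is inserted there.

The stationary law does not depend on $s$ [AL]. The mixing time depends on it strongly.

**No bumping.** If $\alpha_i\equiv1$, the chain moves the card in position $J$ to the top. This is the position-biased random-to-top shuffle of [Jo].

Let $f$ be a probability density on $[0,1]$ of bounded variation, with $\beta:=f(1)=f(1-)>0$. We say that $s$ has *profile* $f$ if:

* **(H1)** $ns_{j_n}\to f(u)$ whenever $j_n/n\to u$, for $u=1$ and for almost every $u$.
* **(H2)** $V(\eta):=\limsup_n n\sum_{j\ge(1-\eta)n}|s_{j+1}-s_j|$ satisfies $V(1)<\infty$ and $V(0+)=0$.

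For example, $s_j=\int_{(j-1)/n}^{j/n}f$ has profile $f$.

Put $v(u)=\int_u^1f$, and solve $x'=v(x)$, $x(0)=0$. Then $q(a)=f(x(a))v(x(a))$ is a probability density on $[0,\infty)$ with mean $1$. Let $\hat q$ be its Laplace transform, and set
$$\gamma=\inf\{-\operatorname{Re}z:\ z\ne0,\ \operatorname{Re}z>-\beta,\ \hat q(z)=1\},\qquad\inf\emptyset=\infty.$$

**Theorem 2.** If $\alpha_i\equiv1$ and $s$ has profile $f$, the chain has cutoff at $n\log n/\min(\beta,2\gamma)$.

When $s$ is uniform on the last $k$ positions, the chain is the reversal of the top to bottom-$k$ shuffle and has the same $d(t)$.

**Theorem 3.** The top to bottom-$k$ shuffle has cutoff for every sequence $2\le k(n)\le n$. There is a constant $\theta_c=0.3428\ldots$ such that the cutoff time is:

1. $n^3\log n/(4\pi^2k(k-1))$, if $k=o(n)$;
2. $n\log n/(2\gamma)$, if $k/n\to\theta\in(0,\theta_c)$, where $-\gamma$ is the largest real part of a nonzero root of $(1+\theta z)e^{(1-\theta)z}=1$;
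3. $k\log n$, if $k/n\to\theta\in[\theta_c,1]$.

Cutoff was known for $k\ge n-\sqrt{(n\log n)/2}$, by Goel [Go]. Jiang [Ji] recently proved it for $k=2$, the Rudvalis shuffle, matching Wilson's lower bound [Wi].

Jonasson [Jo] found the order for all $k$. In case 1 he proved the lower bound and an upper bound four times larger. He asked whether $k=0.9n$ mixes faster than $k=n$, and case 3 shows that it does.

**Bumping.** Here we can treat every jump law. Put $T_n=\sum_{j=2}^n(s_j+\dots+s_n)^{-1}$.

**Theorem 4.** Suppose $\alpha_+\ge\alpha_1\ge\alpha_2\ge\dots\ge\alpha_-$, for constants $0<\alpha_-\le\alpha_+<1$. For $\varepsilon,\eta\in(0,\frac12)$ there is $C=C(\varepsilon,\eta,\alpha_\pm)$ such that, for every $n$ and $s$,
$$(1-\varepsilon)T_n-C/s_n\le t_{\rm mix}(1-\eta)\le t_{\rm mix}(\eta)\le(1+\varepsilon)T_n+C/s_n.$$
Cutoff holds if and only if $s_nT_n\to\infty$, and it then occurs at $T_n$.

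This includes Knutson's bumping rule $\alpha_i\equiv1/q$ [Kn], for which the chain is a Hecke algebra walk. Earlier mixing results for related walks concern particular weights [DR, ABGS, AW].

We do not treat repeated labels, non-monotone $\alpha_i$, or the crossover $\alpha_i\to1$.

### Methods

Theorem 1 rests on an exact identity with a juggling chain (Lemma 7) and a contraction estimate for up to $\delta n$ balls (Lemma 9). The harmonic tuple spaces we use are standard and also appear in [Ji]. The inclusion–exclusion is in the spirit of the $v$-functions of [DP].

Theorems 2 and 3 follow from a general criterion (Theorem 11) that reduces mixing of a deck to two estimates about pairs of cards. Exposing cards one at a time and conditioning on their trajectories is a known idea [Mo, HMR]. Defant [De] used it to prove cutoff for adjacent transpositions on a cycle. Our criterion needs neither reversibility nor a functional inequality.

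Notation is local to each section. Constants $c,C>0$ may change from line to line.

## 2. Two standard tools

**Lemma 5.** Let $q$ be a probability density on $[0,\infty)$ with mean $\mu$ and $q(a)=O(e^{-ba})$. Let $0<g<b$, and suppose $\hat q(z)\ne1$ for all $z\ne0$ with $\operatorname{Re}z\ge-g$. Then the renewal density $m=\sum_{j\ge1}q^{*j}$ satisfies $m(a)=1/\mu+O(e^{-ga})$.

*Proof.* The transform of $m-q$ is $\hat q^2/(1-\hat q)$. In the strip $-g\le\operatorname{Re}z\le1$, the function $\hat q$ is square integrable on vertical lines and tends to $0$ uniformly as $|\operatorname{Im}z|\to\infty$. Move the inversion contour to $\operatorname{Re}z=-g$. The only pole crossed is $0$, with residue $1/\mu$. ∎

For any density with this tail, the same decay shows that $\hat q=1$ has finitely many roots in the strip. All nonzero roots have negative real part. Hence $\gamma>0$ and, taking $q$ uniform on $[0,1]$, also $\xi>0$.

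**Lemma 6** (Wilson's method [Wi, Jo]). Consider a random walk on $S_n$ with step $\sigma$. Suppose that $\mathbb E\varphi(\sigma(j))=\lambda\varphi(j)$ for all $j$, with $|\lambda|<1$, and that always $\sum_j|\varphi(\sigma(j))-\lambda\varphi(j)|\le R$. Then $d(t)\to1$ provided
$$|\lambda|^t\,R^{-1}\sqrt{1-|\lambda|^2}\,\sum_j|\varphi(j)|\to\infty.$$

*Proof.* Choose unit complex numbers $w_j$ with $w_j\varphi(j)=|\varphi(j)|$. Let $\Phi_t=\sum_jw_j\varphi(\text{position of card }j\text{ at time }t)$. The differences $\Phi_{t+1}-\lambda\Phi_t$ are martingale differences bounded by $R$.

From the identity, $\Phi_t$ therefore has mean $\lambda^t\sum_j|\varphi(j)|$ and variance at most $R^2/(1-|\lambda|^2)$. In stationarity, $\mathbb E|\Phi|^2\le R^2/(1-|\lambda|^2)$. Apply Chebyshev's inequality. ∎

## 3. Proof of Theorem 1

### 3.1 Reduction to juggling

Call $p=t\bmod n\in[n]$ the *pointer*, and call the steps $p=1,\dots,n$ a *sweep*. A step is multiplication by
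$$U_p=\frac{1+X_p}n,\qquad X_p=\sum_{r\ne p}(p\ r).$$
Let $V_\lambda$ be the irreducible representation of shape $\lambda$, with dimension $d_\lambda$. Its *level* is $k=n-\max(\lambda_1,\lambda_1')$. The element $X_p$ is conjugate to a Jucys–Murphy element, so its eigenvalues are contents of boxes of $\lambda$. Thus
$$\|U_p\|_{V_\lambda}\le1-k/n.\tag{1}$$

Let $H_k$ be the space of functions on $[n]^k$ that vanish when two coordinates agree and that sum to zero in each coordinate. We use the $\ell^2$ norm for counting measure.

Let $\lambda=(n-k,\mu)$. By Young's rule, $V_\lambda$ occurs $d_\mu$ times in the functions on distinct $k$-tuples, and does not occur in the functions on distinct $(k-1)$-tuples. So all these copies lie in $H_k$. Counting tableaux gives $d_\lambda\le\binom nkd_\mu$. Hence, for any $Q$ in the group algebra,
$$\sum_{\lambda_1=n-k}d_\lambda\|Q\|^2_{{\rm HS}(V_\lambda)}\le\binom nk\|Q\|^2_{{\rm HS}(H_k)}.\tag{2}$$
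The same holds for $\lambda_1'=n-k$, with $H_k\otimes\mathrm{sgn}$ in place of $H_k$.

Let $0<\delta\le1/20$, $1\le k\le\delta n$ and $\chi\in\{0,2\}$. Put $a=1/(n-k-\chi)$, which is at most $2/n$ for large $n$. For $b\le k$, view a tuple $x$ of $b$ distinct sites as the positions of $b$ labelled balls, and define
$$T_p(x,y)=\begin{cases}1&p\notin x,\ y=x,\\ a&p\in x,\ y=(p\ r)x\text{ for some }r\ne p,\\ -\chi a&p\in x,\ y=x,\\ 0&\text{otherwise.}\end{cases}$$
Nothing happens until the pointer reaches a ball. That ball is then *thrown* to a site $r$, and any ball at $r$ is displaced to $p$. For $b=k$ and $\chi=0$, the throws to vacant sites have total weight $1$ and form Warrington's juggling chain [Wa], with labelled balls.

**Lemma 7.** On $H_k$ (with $\chi=0$) and on $H_k\otimes\mathrm{sgn}$ (with $\chi=2$), the element $U_p$ acts as
$$f\mapsto\pm\Big(1-\frac{k+\chi}n\Big)fT_p.$$

*Proof.* Up to sign, $nU_pf(y)=\sum_{r\in[n]}f((p\ r)y)-\chi f(y)$.

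If $p\notin y$, this equals $(n-k-\chi)f(y)+\sum_{r\in y}f((p\ r)y)$.

If $y_i=p$, the terms with $r=p$ or $r\notin y$ add up to the sum of $f$ over its $i$th coordinate, which is zero. What remains is $\sum_{r\in y,\,r\ne p}f((p\ r)y)-\chi f(y)$.

In both cases we obtain $a^{-1}(fT_p)(y)$. ∎

### 3.2 Estimates for the juggling matrices

Every column sum of $|T_p|$ is at most $1+ba$. The rows $x\ni p$ contribute at most $(b+1)a$ to it.

**Lemma 8.** On $k$-tuples, $\|T_1\cdots T_n\|_{\rm HS}^2\le(Ck)^k$ for an absolute constant $C$.

*Proof.* An initially occupied site stays occupied until the pointer reaches it. So, for a given initial $x$, at each of the $k$ steps $p\in x$ only rows containing $p$ contribute.

Multiplying the column bounds shows that every entry of $|T_1|\cdots|T_n|$ is at most $((k+1)a)^ke^{2k}$. The sum of all entries is at most $n^ke^{2k}$. Multiply these two bounds. ∎

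**Lemma 9.** For every $0<g<\xi$ there are $L\in\mathbb N$ and $\delta>0$ such that, for large $n$, all $1\le k\le\delta n$, both values of $\chi$, and all $f\in H_k$,
$$\|f(T_1\cdots T_n)^L\|\le e^{-gLk}\|f\|.$$

*Proof.* We use the Schur test: the squared norm of a matrix is at most its largest absolute row sum times its largest absolute column sum.

For $A\subseteq[k]$, let $S_A$ be $(T_1\cdots T_n)^L$ on tuples indexed by $A$, extended by zero to tuples with repetitions. Let $K$ be the same matrix for one ball. The parameter $a$ is the same throughout.

*Step 1: counting throws.* Fix $A\subseteq B\subseteq[k]$ with $|B|=b\ge1$, and distinct initial positions for the balls of $B$. The entries of $S_A\otimes K^{\otimes(B\setminus A)}$ are sums of weights of trajectories. The balls of $A$ interact, and each other ball moves alone. The total absolute weight of the trajectories with a given endpoint, over all starting points, is at most
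$$(1+a)^{bLn}\le e^{2Lb}.\tag{3}$$

The absolute weights of the outcomes of one throw sum to $w=(n-1+\chi)a\in[1,1+2\delta]$. Dividing them by $w$ defines a random trajectory. A set $E$ of trajectories then has absolute weight $\mathbb E[w^N;E]$, where $N$ is the number of throws.

Call a throw *high* if it lands at least $n/2$ sites ahead of the pointer. Each throw is high with conditional probability at least $1/3$. After a high throw, the ball waits at least $n/2$ steps, because being displaced only postpones its turn. So there are at most $(2L+1)b$ high throws.

Thus $N$ is dominated by a sum of $(2L+2)b$ independent geometric variables of parameter $1/3$. With $C_L=3^{2L+2}$,
$$\mathbb E\,w^{2N}\le\mathbb E\,(5/4)^N\le C_L^b.\tag{4}$$

*Step 2: one ball.* Let $K_0$ be the matrix $K$ for $a=1/(n-1)$ and $\chi=0$. Under $K_0$, a ball starting at $x$ is first thrown at time $x$. The gaps between its throws are independent and uniform on $\{1,\dots,n-1\}$. If $u_n$ is the corresponding renewal sequence, then for $L\ge3$,
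$$K_0(x,y)=\frac1{n-1}\sum_{t=(L-1)n+y+1}^{Ln}u_n(t-x).$$

Let $m$ be the renewal density of the uniform law on $[0,1]$. Then $nu_n(t)-m(t/n)\to0$ uniformly for $n<t\le Ln$. Indeed, each convolution power converges as a Riemann sum, and $n$ times the $j$th power is at most $2(2L)^{j-1}/(j-1)!$.

Fix $g<g'<\xi$. Lemma 5 gives $m(t)=2+O(e^{-g't})$, so
$$\Big|K_0(x,y)-\frac{2(n-y)}{n^2}\Big|\le\frac{Ce^{-g'L}+o(1)}n,$$
with $C$ independent of $L$. The main term does not depend on $x$. We can therefore fix $L$ so that, for large $n$, $\|uK_0\|\le\frac14e^{-gL}\|u\|$ whenever $\sum_xu(x)=0$.

Each trajectory allowed by $K_0$ has at least as much weight under $K$. So the absolute row sums of $K-K_0$ are at most $\mathbb Ew^N-1$. By (4), this tends to $0$ with $\delta$, uniformly in large $n$. The column sums are bounded by (3). Hence, for small $\delta$,
$$\|uK\|\le\tfrac12e^{-gL}\|u\|\qquad\text{whenever }\textstyle\sum_xu(x)=0.\tag{5}$$

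*Step 3: interactions.* Define
$$W_B=\sum_{A\subseteq B}(-1)^{|B\setminus A|}S_A\otimes K^{\otimes(B\setminus A)}.$$
Möbius inversion gives
$$S_{[k]}=\sum_{B\subseteq[k]}W_B\otimes K^{\otimes([k]\setminus B)}.\tag{6}$$
We bound $W_B$ restricted to rows with distinct coordinates.

In a trajectory $(x_j(t))_{j\in B}$, call ball $i$ *isolated* if $\{x_i(t-1),x_i(t)\}$ is disjoint from $\{x_j(t-1),x_j(t)\}$ for all $t$ and all $j\ne i$. By the definition of $T_p$, the weight of such a trajectory does not depend on whether $i\in A$. So every trajectory with an isolated ball cancels in $W_B$.

Call a throw a *collision* if it lands on a site $r\ne p$ that was occupied before the step. A ball that is isolated so far can lose its isolation only by being thrown in a collision, or by being the sole occupant of a collision's target. So the event $E$ that no ball is isolated requires at least $b/2$ collisions.

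Each throw is a collision with conditional probability at most $2\delta$. For any integer $M\ge1$ and any $A$, (4) gives
$$\mathbb P(E)\le\mathbb P(N>Mb)+2^{Mb}(2\delta)^{b/2}\le\epsilon^b,\qquad\epsilon:=C_L(4/5)^M+2^M\sqrt{2\delta}.$$
By Cauchy–Schwarz and (4), the absolute row sums of $W_B$ are at most $2^b(C_L\epsilon)^{b/2}$. By (3), its absolute column sums are at most $2^be^{2Lb}$. Choosing $M$ large and then $\delta$ small, we obtain
$$\|W_B\|\le(\tfrac12e^{-gL})^{|B|}.\tag{7}$$

A function $f\in H_k$ sums to zero in each coordinate outside $B$, and is supported on tuples whose $B$-coordinates are distinct. By (5) and (7), each of the $2^k$ terms of (6) maps $f$ to a vector of norm at most $(\frac12e^{-gL})^k\|f\|$. ∎

### 3.3 High levels

**Lemma 10.** The law after one sweep dominates a measure $\nu$ of mass $1-o(1)$ with $\nu(\sigma)\le8^n/n!$ for all $\sigma$.

*Proof.* A sweep uses the transpositions $(p\ r_p)$, where $p\mapsto r_p$ is a uniformly random map $[n]\to[n]$. The expected number of cycles of this map is at most $\sum_{j\le n}1/j$. Let $\nu$ be the contribution of the maps with at most $\sqrt n$ cycles. We count such maps with a given product $\sigma$.

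Delete one pair $(p,r_p)$ from each cycle of the map. The remaining transpositions form a forest. Their product $\sigma'$ differs from $\sigma$ by at most $\sqrt n$ transpositions. So there are $e^{o(n)}$ choices for $\sigma'$ and the deleted pairs.

The vertex sets of the trees are the cycles of $\sigma'$, and each tree is noncrossing when drawn in that cyclic order [GY]. This follows by induction, since a transposition joining two cycles concatenates them and joins the first points of the two arcs.

There are $\frac1{2j-1}\binom{3j-3}{j-1}\le7^j$ noncrossing trees on $j$ points. So there are at most $7^n$ possible forests. The forest and the deleted pairs determine the map, by orienting each tree towards its deleted $p$. Hence $\nu(\sigma)\le7^ne^{o(n)}/n^n\le8^n/n!$. ∎

### 3.4 Conclusion

*Upper bound.* Fix $g<\xi$ and $\varepsilon>0$, and take $L,\delta$ from Lemma 9. Put
$$j=\Big\lceil\frac{(1+\varepsilon)\log n}{2(1+g)L}\Big\rceil.$$
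Let $\nu'$ be $\nu$ followed by $1+jL$ sweeps. By Plancherel's formula,
$$n!\sum_\sigma\Big(\nu'(\sigma)-\frac{\nu(S_n)}{n!}\Big)^2=\sum_{\lambda\ne(n)}d_\lambda\|\widehat{\nu'}(\lambda)\|^2_{\rm HS}.$$
We split the right side into three parts.

* The sign representation contributes at most $(1-2/n)^{2jLn}=o(1)$.
* By (1) and Lemma 10, the levels above $\delta n$ contribute at most $8^n(1-\delta)^{2jLn}=o(1)$.
* For levels $1\le k\le\delta n$, use $\|\hat\nu(\lambda)\|\le1$, (2), and Lemmas 7–9. These levels contribute at most
$$2\sum_{k\ge1}\binom nk(Ck)^ke^{-2(1+g)jLk}\le2\sum_{k\ge1}(Ce\,n^{-\varepsilon})^k=o(1).$$

Since $\nu$ has mass $1-o(1)$, it follows that $d((2+jL)n)\to0$. Now let $g\uparrow\xi$ and $\varepsilon\downarrow0$.

*Lower bound.* We use the eigenfunction of [MPS]. In a rotating frame, each step exchanges position $1$ with a uniform position and then applies $j\mapsto j-1\pmod n$.

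Let $\zeta$ be a root of $e^z=1+z$ with real part $\xi$. By Hurwitz's theorem there are $\zeta_n\to\zeta$ such that $\omega=e^{\zeta_n/n}$ satisfies $\sum_{i=1}^{n-1}\omega^i=n-1$. Put $\varphi(j)=\omega^{j-1}-1$ and $\lambda=(1-1/n)/\omega$. Then $\sum_j\varphi(j)=0=\varphi(1)$, and
$$(1-1/n)\varphi(j-1)+\varphi(n)/n=\lambda\varphi(j)\qquad(j\ge2).$$
So $\varphi$ is a one-card eigenfunction, with $|\lambda|=1-(1+\xi+o(1))/n$ and $\sum_j|\varphi(j)|\ge cn$.

All but two cards move by one position, so Lemma 6 applies with $R=O(1)$. It gives $d(t)\to1$ whenever $|\lambda|^t\sqrt n\to\infty$. This proves Theorem 1. ∎

## 4. A two-card criterion

For each $n$, let $g_1,g_2,\dots$ be i.i.d. random permutations of $[n]$, and put $G_t=g_t\circ\dots\circ g_1$. In the applications, each $g_t$ is a long block of shuffles. Define
$$\Delta_t(x,y)=\big\|\mathcal L(G_t)-\mathcal L(G_t\circ(x\ y))\big\|_{\rm TV}.$$

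Let $\varphi_1,\dots,\varphi_m:[n]\to[0,1]$ sum to $1$ and have averages $\bar\varphi_i\ge c_0>0$. Put $\psi_i=\varphi_i-\bar\varphi_i$. Call $x,y$ *neighbours* if $\varphi_i(x)\varphi_i(y)>0$ for some $i$.

**Theorem 11.** Let $m$, $c_0$, $C_0$ and $\rho\in(0,\frac15)$ be independent of $n$. Assume:

* **(S)** For large $n$, $\Delta_1(x,y)\le\rho$ for all neighbours $x,y$.
* **(P)** For each fixed $t$ and $i$, $\ \limsup_n\max_{x\ne y}|\mathbb E\,\psi_i(G_tx)\psi_i(G_ty)|\le C_0\rho^t$.

If $A\log(1/(5\rho))>1$, then the relative entropy of $G_{\lceil A\log n\rceil}$ with respect to the uniform law tends to $0$. By Pinsker's inequality, so does the total variation distance.

*Proof.* Put $t=\lceil A\log n\rceil$, and expose the cards in a uniformly random order. By the chain rule, the relative entropy is $\sum_{r=2}^nH_r$, where $H_r$ is defined as follows. Choose a uniform $r$-set $F$ and a uniform $x\in F$. Then $H_r$ is the expected relative entropy of $G_t(x)$ given $F$, $x$ and $G_t|_{F^c}$, with respect to the uniform law on $G_t(F)$.

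On $r$-sets we use norms and inner products for the uniform probability measure. A density $1+h$ has relative entropy equal to the average of $\Phi(h)=(1+h)\log(1+h)-h$, and
$$\Phi(h)\le\min(h^2,|h|\log n)\qquad(-1\le h\le n-1).\tag{8}$$

We use the following observation twice. For $y,y'\in F$, the conditional laws of $G_s(y)$ and $G_s(y')$ given $G_s|_{F^c}$ are at expected $\ell^1$ distance at most $2\Delta_s(y,y')$. To see this, apply the map $\sigma\mapsto(\sigma|_{F^c},\sigma(y))$ to $G_s$ and to $G_s\circ(y\ y')$.

*Step 1: $r\le\log^2n$.* Put $\Delta_s=\max_{x,y}\Delta_s(x,y)$. Conditioning on $G_s$ gives
$$\Delta_{s+1}(x,y)\le\mathbb E\Delta_1(G_sx,G_sy).$$
Also $\Delta_{s+s'}\le\Delta_s\Delta_{s'}$. Indeed, $\mathcal L(G_s)-\mathcal L(G_s\circ(x\ y))$ is a positive combination of measures $\delta_\sigma-\delta_{\sigma\circ(x\,y)}$, with total coefficient $\Delta_s(x,y)$.

Since $\sum_i\psi_i=0$, (P) shows that for a large fixed $s$, all large $n$ and all $x\neq y$,
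$$\sum_i\frac{\mathbb E\varphi_i(G_sx)\varphi_i(G_sy)}{\bar\varphi_i}=1+\sum_i\frac{\mathbb E\psi_i(G_sx)\psi_i(G_sy)}{\bar\varphi_i}\ge\frac12.$$
So $G_sx$ and $G_sy$ are neighbours with probability at least $c_0/2$. Hence $\Delta_{s+1}\le1-c_0(1-\rho)/2$, and $\Delta_t\le n^{-c}$.

The conditional laws of $G_t(y)$, $y\in F$, average to the uniform law on $G_t(F)$. So the observation and (8) give $H_r\le2n^{-c}\log n$. These values of $r$ contribute $o(1)$.

*Step 2: conditional kernels.* Now let $r>\log^2n$. Put $F_s=G_s(F)$. Let $\mathcal F_s$ be generated by $F$, $x$ and $G_j|_{F^c}$ for $j\le s$. Define
$$M_s(y,z)=\mathbb P(g_s(y)=z\mid\mathcal F_s),\qquad y\in F_{s-1},\ z\in F_s.$$
These matrices are doubly stochastic. The conditioning constrains each $g_s$ separately, so the $g_s$ remain independent given $\mathcal F_t$. The conditional density of $G_t(x)$ is therefore $1+h_t$, where
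$$h_t=h_0M_1\cdots M_t,\qquad h_0=r\mathbf 1_x-1.$$
By convexity, $H_r$ is at most the expected average of $\Phi(h_t)$.

On $F_s$ define the symmetric stochastic matrix
$$\Pi_s(y,y')=\sum_i\frac{\varphi_i(y)\varphi_i(y')}{\sum_{z\in F_s}\varphi_i(z)},$$
omitting terms with zero denominator. Put $R_s=(I-\Pi_{s-1})M_s$.

The absolute row and column sums of $R_s$ are at most $2$. By (S) and the observation, each absolute row sum has conditional mean at most $2\rho$ given $\mathcal F_{s-1}$. Thus, for $\mathcal F_{s-1}$-measurable $v$,
$$\mathbb E\|vR_s\|_1\le2\rho\,\mathbb E\|v\|_1,\qquad\mathbb E\|vR_s\|_p^2\le4\rho\,\mathbb E\|v\|_p^2\quad(p=1,2).\tag{9}$$
For $p=2$ this uses $(vR_s)(z)^2\le2\sum_yv(y)^2|R_s(y,z)|$.

Each $F_s$ is a uniform $r$-set. By Hoeffding's inequality, every $\varphi_i$ has average at least $c_0/2$ on $F_s$, except with probability at most $me^{-c_0^2r/2}$. Outside this exceptional event, Jensen's inequality gives
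$$\|v\Pi_s\|_2^2\le\frac2{c_0}\sum_i\langle v,\varphi_i\rangle^2\le\frac2{c_0}\|v\|_1^2.\tag{10}$$
All vectors below are bounded by a fixed power of $n$, since $t=O(\log n)$. The exceptional events therefore contribute errors smaller than every power of $n$, uniformly in $r$. We write $\epsilon_n$ for such errors, and put $[v]=(\mathbb E\|v\|_2^2)^{1/2}$.

*Step 3: contraction in $L^2$.* Let $v$ be $\mathcal F_0$-measurable with mean zero. Then
$$\langle vM_1\cdots M_s,\varphi_i\rangle=\mathbb E\Big[\frac1r\sum_{y\in F}v(y)\psi_i(G_sy)\,\Big|\,\mathcal F_s\Big].$$
For fixed $s$, Jensen's inequality and (P) bound its second moment by $(1/r+C_0\rho^s+o(1))[v]^2$. By (10), for large $n$,
$$[vM_1\cdots M_s\Pi_s]\le C\rho^{s/2}[v]+\epsilon_n,$$
with $C$ independent of $s$.

Write $M_s=\Pi_{s-1}M_s+R_s$ and expand according to the last occurrence of $\Pi$:
$$M_1\cdots M_\ell=R_1\cdots R_\ell+\sum_{s=0}^{\ell-1}M_1\cdots M_s\Pi_sM_{s+1}R_{s+2}\cdots R_\ell.$$
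With (9), this gives $[vM_1\cdots M_\ell]\le C\ell(4\rho)^{\ell/2}[v]+\epsilon_n$. Fix $\ell$ so that the coefficient is at most $(5\rho)^{\ell/2}$.

The same argument applies from any starting time. Iterating it, for every $\mathcal F_j$-measurable $v$ of mean zero,
$$[vM_{j+1}\cdots M_t]\le C(5\rho)^{(t-j)/2}[v]+\epsilon_n.\tag{11}$$

*Step 4: the initial point mass.* Expand instead according to the first occurrence of $\Pi$. This gives $h_t=h'+h''$, where
$$h'=h_0R_1\cdots R_t,\qquad h''=\sum_{j=0}^{t-1}h_0R_1\cdots R_j\Pi_jM_{j+1}\cdots M_t.$$
Since $\|h_0\|_1\le2$, (9) gives $\mathbb E\|h'\|_1\le2(2\rho)^t$.

By (9) and (10), the mean-zero vector $v_j=h_0R_1\cdots R_j\Pi_j$ satisfies $[v_j]\le C(4\rho)^{j/2}+\epsilon_n$. So (11) gives $[h'']\le Ct(5\rho)^{t/2}+\epsilon_n$.

By (8), $\Phi(h_t)\le2|h'|\log n+4(h'')^2$ pointwise. Hence $H_r\le C(5\rho)^t\log^2n+\epsilon_n$. The sum over $r$ tends to $0$ by the choice of $A$. ∎

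## 5. Proof of Theorem 2

Put $\kappa=\min(\beta,2\gamma)$ and $v_n(j)=\sum_{i>j}s_i$. By (H1) and (H2), the numbers $ns_j$ are bounded and $v_n(j)=v(j/n)+o(1)$ uniformly. Moreover $v_n(j)\ge c(n-j)/n$, and $v_n(n-i)\sim\beta i/n$ for $i=o(n)$.

### One and two cards

Let $X_t$ be the process on $[0,1]$ that follows the flow $x'=v(x)$ and jumps to $0$ at rate $f(X_t)$.

Rescale time and position by $n$. Then two distinct cards whose starting points converge have as their limit two independent copies of $X$, jointly with their jump times.

Indeed, a card at $j$ is picked with probability $s_j$ and moves to $j+1$ with probability $v_n(j)$. Between picks it follows the flow up to $o(1)$, by Doob's and Gronwall's inequalities. The flow spends zero time in the null set excluded by (H1), so the integrated pick rates converge by bounded convergence. Finally, each rate depends only on the card's own position, and the two cards are never picked together.

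The flow approaches $1$ uniformly in its starting point. So, for each $b<\beta$, the first jump time of $X$ has tail $O(e^{-ba})$, uniformly in the starting point. Let $\tau$ be the first time a given card is picked. Applying the Markov property over long blocks, we get, for each $b<\beta$ and all large $n$,
$$\max_j\mathbb P_j(\tau>an)\le C_be^{-ba}\qquad\text{for all }a\ge0.\tag{12}$$

### Upper bound

Fix $0<\kappa'<\kappa$. We apply Theorem 11 to blocks of $Ln$ steps, with $\rho=e^{-\kappa'L}$. For the $\varphi_i$ take tent functions of $j/n$ with supports of length at most $\delta$.

*Condition (P).* The times between jumps of $X$ have density $q$. Let $m$ be their renewal density. Let $\psi$ be continuous with $\int_0^1\psi=0$, and put $Z(a)=\psi(x(a))v(x(a))$. Then $\int_0^\infty Z=0$, so Lemma 5 gives
$$\mathbb E_0\psi(X_t)=Z(t)+(Z*m)(t)=O(e^{-\kappa't/2}).$$
Conditioning on the first jump gives the same bound uniformly over starting points. The two-card limit now yields (P), with uniformity in the two initial positions following by compactness.

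*Condition (S).* Take two decks that differ by exchanging the cards at $x<y$, where $y-x\le\delta n$. At each step, try to pick the same *card* in both decks, using a maximal coupling.

Until this fails, the unpicked cards that started in $[x,y]$ occupy the same interval $I_t$ in both decks. All other cards are in identical positions. Inside $I_t$, each card other than the two exchanged ones has positions differing by at most one. So the failure probability in one step is at most
$$2\sum_{j,\,j+1\in I_t}|s_{j+1}-s_j|.$$

Let $j\le(1-\eta)n$. Whenever $j\in I_t$, a position beyond $j$ is picked in the first deck with probability at least $v(1-\eta)/2$, and this increases $\min I_t$. Now $\min I_t$ never decreases, and $|I_t|\le\delta n+1$. So the expected number of steps with $j\in I_t$ is at most $2(\delta n+1)/v(1-\eta)$.

For larger $j$ we use the trivial bound $Ln$. The total failure probability in one block is at most
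$$\frac{4\delta V(1)}{v(1-\eta)}+2LV(\eta)+o(1).\tag{13}$$

If there is no failure, the decks agree once both exchanged cards have been picked. By (12), with $\kappa'<b<\beta$, the probability that one of them is not picked in the block is at most $\rho/2$ for large $L$. Choose $\eta$ and then $\delta$ so that (13) is less than $\rho/2$. This proves (S).

Theorem 11 now gives
$$\limsup_n\frac{t_{\rm mix}}{n\log n}\le\frac L{\kappa'L-\log5}.$$
Let $L\to\infty$ and $\kappa'\uparrow\kappa$.

### Lower bounds

The cards picked so far occupy the top positions. When there are $j$ of them, their number increases with probability $v_n(j)$. So the time until only $\lfloor\log n\rfloor$ cards remain unpicked is a sum of independent geometric variables. It has mean at least $(1-o(1))n\log n/\beta$ and variance $O(n^2)$.

Until that time, the bottom $\lfloor\log n\rfloor$ cards are in their original relative order. Hence $d(t)\to1$ for $t\le(1-\varepsilon)n\log n/\beta$.

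Next let $z\ne0$ satisfy $\hat q(z)=1$ and $\operatorname{Re}z>-\beta$. By (12), $\mathbb E_1e^{-w\tau/n}\to\hat q(w)$ locally uniformly on $\operatorname{Re}w>-\beta$. Hurwitz's theorem gives $z_n\to z$ with $\mathbb E_1e^{-z_n\tau/n}=1$.

Put $\lambda=e^{z_n/n}$ and $\varphi(j)=\mathbb E_j\lambda^{-\tau}$. Then $\varphi(1)=1$, and $\varphi$ is bounded by (12). Conditioning on the first step shows that $\varphi$ is a one-card eigenfunction with eigenvalue $\lambda$. The eigenvalue equation reads
$$v_n(j)(\varphi(j+1)-\varphi(j))=(\lambda-1)\varphi(j)+s_j(\varphi(j)-1)=O(1/n).$$
Thus $|\varphi(j+1)-\varphi(j)|\le C/(n-j)$. It follows that $\sum_j|\varphi(j)|\ge cn$ and that Lemma 6 applies with $R=O(\log n)$. It gives $d(t)\to1$ for $t\le(1-\varepsilon)n\log n/(2|\operatorname{Re}z|)$. ∎

## 6. Proof of Theorem 3

By passing to subsequences, it suffices to treat the case $k/n\to\theta\in[0,1]$.

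### The case $\theta>0$

Theorem 2 applies, with $\beta=1/\theta$ and $\hat q(z)=e^{-(1-\theta)z}/(1+\theta z)$. For $\theta=1$, the equation $\hat q=1$ has no nonzero root.

For $\theta<1$, put $r=(1-\theta)/\theta$. Write $\theta z=-a+iy$ with $0<a<1$ and, by symmetry, $y\ge0$. Comparing moduli and arguments, $\hat q(z)=1$ is equivalent to $y=\sqrt{e^{2ra}-(1-a)^2}$ together with
$$\Theta(a,r):=r\sqrt{e^{2ra}-(1-a)^2}+\arccos\big((1-a)e^{-ra}\big)\in2\pi\mathbb Z.$$
The function $\Theta$ increases in both variables, and $\Theta(0,r)=0$. So $2\gamma<\beta$ exactly when $\Theta(\frac12,r)>2\pi$. This means $r>r_c\approx1.9168$, or equivalently $\theta<\theta_c:=1/(1+r_c)$. Cases 2 and 3 follow.

### The case $k=o(n)$

Call the last $k$ positions the *bag*, and put $\tau_n=n\lfloor n^2/(k(k-1))\rfloor$. For a given card, let $P_t$ be the number of times it has been picked, and $N_t$ the number of steps it has started in the bag. Put
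$$Y_t=\min(\text{position at time }t,\ n-k+1)+nP_t,\qquad Z_t=Y_t-Y_0-t.$$

Then $Z_t=kP_t-N_t$. This is a martingale with increments at most $k$ in absolute value, and $\langle Z\rangle_t=(k-1)N_t$. Since $P_t=(t+Z_t)/n+O(1)$, we have
$$N_t=kt/n-(1-k/n)Z_t+O(k).$$
Taking expectations gives $\mathbb EZ_t^2=O(n^2)$ for $t=O(\tau_n)$. Consequently $\langle Z\rangle_{\lfloor u\tau_n\rfloor}/n^2\to u$ in probability.

For two cards, the martingale $D=Y-Y'$ lies in $n\mathbb Z$ exactly when both are in the bag. If $B_t$ counts such steps, then $\langle Z,Z'\rangle_t=-B_t$. At such a step, $D$ jumps by $\pm k$ with probability $1/k$ each.

Let $\Psi$ be the piecewise linear interpolation of $u^2/n$ at the points of $n\mathbb Z$. Then $\Psi(D)$ has drift $2$ at these steps, and nonnegative drift otherwise. So $2\mathbb EB_t\le\mathbb E\Psi(D_t)=O(n)$ for $t=O(\tau_n)$.

By the martingale central limit theorem, $(Z,Z')/n$ converges on the time scale $\tau_n$ to two independent standard Brownian motions.

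Apply Theorem 11 to blocks of $L\tau_n$ steps, with $\rho=e^{-4\pi^2L}$ and tent functions of width $\delta$ on the circle $\mathbb R/\mathbb Z$.

*Condition (P).* The block length is a multiple of $n$, and a card's position agrees with $Y$ modulo $n$ up to $o(n)$. For Brownian motion on the circle, the expectation of a continuous mean-zero function at time $u$ is $O(e^{-2\pi^2u})$. This gives (P).

*Condition (S).* Both $Y$ and $Y'$ move through the set $\{1,\dots,n-k+1\}+n\mathbb Z$ in increasing order, by at most one element per step. So $D$ cannot cross a multiple of $n$ without hitting it.

For neighbours, $D_0$ is within $\delta n+k$ of $n\mathbb Z$. By the Brownian limit, for small $\delta$ and large $n$, the two cards are in the bag together before time $\tau_n/2$ with probability at least $1-\rho/2$.

Couple two decks that differ by exchanging these cards. Pick the same positions until both cards are in the bag. From then on the two bags have the same contents, and we pick the same cards. The decks agree once both exchanged cards have been picked, which takes $O(k)=o(\tau_n)$ further steps in expectation. This proves (S).

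Letting $L\to\infty$ gives the upper bound $(1+o(1))\tau_n\log n/(4\pi^2)$.

The lower bound is Jonasson's. In [Jo, §4.1.1] he finds the one-card eigenfunction $\varphi(j)=\lambda^{\min(j-1,n-k)}$, with $1-|\lambda|\sim2\pi^2/\tau_n$ and $|1-\lambda|=O(1/n)$. Lemma 6, with $R=O(k/n)$, gives $d(t)\to1$ whenever $|\lambda|^t\sqrt n\to\infty$. ∎

## 7. Proof of Theorem 4

Write $T=T_n$ and $F(i)=s_{n-i}+\dots+s_n$. Then $T=\sum_{i=0}^{n-2}1/F(i)$. In particular $T\ge n-1$, and $F(i)\ge(i+1)/T$ for $i\le n-2$.

### The chain as a cascade

Let $c_k\in\{0,\dots,k-1\}$ be the number of smaller balls behind ball $k$. These *codes* determine the state. In stationarity they are independent, with laws $\pi_k(c)\propto\alpha_1\cdots\alpha_c$ [AL, §4].

In a given step, consider the first ball with label at most $k$ to be carried. Let the *input* $D_k$ be the number of balls with label at most $k$ behind it when it is picked up. Put $D_k=k$ if no such ball is carried. Then $D_n=n-J$, and the rules of the chain give:

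* If $D_k>c_k$, then $c_k$ is unchanged and $D_{k-1}=D_k-1$.
* If $D_k<c_k$, then $c_k$ decreases by one and $D_{k-1}=D_k$.
* If $D_k=c_k$, then $c_k$ climbs repeatedly, from $c$ to $c+1$ with probability $\alpha_{c+1}$, until it fails or reaches $k-1$. Its final value is $D_{k-1}$.

So, conditionally on the jumps and the trajectories of the higher codes, $c_k$ is a Markov chain with known inputs. An input $D$ changes its density $u$ with respect to $\pi_k$ to
$$u'(c)=\begin{cases}u(c)&c<D,\\ \alpha_{c+1}u(c+1)+(1-\alpha_{c+1})u(D)&c\ge D,\end{cases}\tag{14}$$
where $\alpha_k$ is read as $0$. We need three facts.

**(a)** The oscillation of $u$ never increases, and each zero input multiplies it by at most $\alpha_+$. So after $Z$ zero inputs, a code started at $c$ is within $C\alpha_+^Z\alpha_-^{-c}$ of $\pi_k$ in total variation.

**(b)** Let a counter $N$ start at the initial value of $c_k$ and decrease by one whenever $D_k<N$. Then the conditional law $p$ of $c_k$ satisfies
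$$p(c)\le\mathbf 1_{c\ge N}\,\pi_k(c)/\pi_k(N)\le\mathbf 1_{c\ge N}\,\alpha_+^{c-N}.$$
An input $D\ge N$ preserves the first inequality, by (14). An input $D<N$ shifts $p$ and $N$ down by one, which preserves it because the $\alpha_i$ are nonincreasing.

**(c)** Suppose that the last $D_n$ positions hold $h$ balls with label at most $k$. Given the past and $D_n$, we have $\mathbb P(D_k\ge h+\ell)\le\alpha_+^\ell$. This is because a carried ball with label above $k$ passes each ball with label at most $k$ with probability at most $\alpha_+$.

### Upper bound

*The codes become small.* Fix $\ell$ with $(1-\alpha_+^\ell)^{-1}\le1+\varepsilon$. By (c), a counter at $N\ge\ell$ decreases with conditional probability at least $(1-\alpha_+^\ell)F(N-\ell)$.

For $m\ge\ell$, the time until $N\le m$ is therefore dominated by a sum of independent geometric variables. Their parameters $p_i$ satisfy $\sum_i1/p_i\le(1+\varepsilon)T$ and $p_i\ge cm/T$.

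A geometric variable $G$ of parameter $p$ satisfies $\mathbb Ee^{\theta G}\le(1-\theta/p)^{-1}$ for $\theta<p$. Taking $\theta$ to be a small multiple of $m/T$ shows that the sum exceeds $(1+2\varepsilon)T$ with probability at most $e^{-cm}$. Together with (b), this gives, from any initial state,
$$\mathbb P(c_k(t)\ge m)\le Ce^{-cm}\qquad\text{for all }k,\ m\text{ and }t\ge(1+2\varepsilon)T.\tag{15}$$

*The codes mix.* Let $d_i(t)$ be the distance of the top $i$ codes $(c_n,\dots,c_{n-i+1})$ from stationarity. Let $t<t'$ and $k=n-i$, and let $Z_k$ count the zero inputs to $c_k$ during $(t,t']$. By (a),
$$d_{i+1}(t')\le d_i(t')+\mathbb E\min\big(1,\ C\alpha_+^{Z_k}\alpha_-^{-c_k(t)}\big).\tag{16}$$

By (c), each step gives a zero input with conditional probability at least $(1-\alpha_+)s_n$. So, for any fixed $i_0$, (15) and (16) give $d_{\min(i_0,n)}\le\eta/2$ by time $(1+2\varepsilon)T+C/s_n$.

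Next suppose $i_0\le i<n$ and $t\ge(1+2\varepsilon)T$. Put $h=\lfloor(1-\alpha_+)i/2\rfloor$ and
$$t'=t+\lceil\sqrt i/F(h)\rceil\le t+CT/\sqrt i.$$
By changing the top $i$ codes on an event of probability $d_i(t)$, we may assume that they are stationary at time $t$. They then remain stationary. The other codes at time $t$ still satisfy (15).

In stationarity, the top $i$ codes are independent, and each is zero with probability at least $1-\alpha_+$. A ball with code zero lies behind all smaller balls. So at any given time, except with probability $e^{-ci}$, the last $h$ positions contain no ball with label at most $n-i$.

The expected number of steps in $(t,t']$ at which $D_n\le h$ and this property fails is at most $(\sqrt i+1)e^{-ci}$. At every other step with $D_n\le h$, fact (c) shows that each $c_k$ with $k\le n-i$ receives a zero input with conditional probability at least $1-\alpha_+$.

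A binomial estimate therefore gives $\mathbb P(Z_k<c\sqrt i)\le Ce^{-c\sqrt i}$. By (15) and (16),
$$d_{\min(2i,n)}(t')\le d_i(t)+Cie^{-c\sqrt i}.$$

Apply this with $i=i_0,2i_0,4i_0,\dots$. For large $i_0$, the total extra time is at most $\varepsilon T$ and the total extra error is at most $\eta/2$. Renaming $\varepsilon$ gives the upper bound.

### Lower bound and the cutoff criterion

Start with ball $n$ in front. By (b), $c_n\ge N$. The time for $N$ to reach $m$ is a sum of independent geometric variables with parameters $F(m),\dots,F(n-2)$. It has mean at least $T-m/s_n$ and variance at most $T/s_n$.

Choose a constant $m$ with $\pi_n(c_n>m)<\eta/2$. Chebyshev's inequality gives
$$t_{\rm mix}(1-\eta)\ge T-m/s_n-C\sqrt{T/s_n}\ge(1-\varepsilon)T-C'/s_n.$$

The two bounds give cutoff at $T$ when $s_nT\to\infty$.

Suppose instead that $s_nT$ is bounded along a subsequence. Then $s_n\to0$ and $t_{\rm mix}(1/4)=O(1/s_n)$ along it. If ball $1$ starts last, it stays last until $J=n$. In stationarity it is last with probability at most $\alpha_+^{n-1}$, since this requires $c_k\ge1$ for all $k\ge2$. Hence
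$$d(t)\ge(1-s_n)^t-\alpha_+^{n-1}.$$
So $t_{\rm mix}(\eta)\ge(1-o(1))\log(1/\eta)/s_n$ for every $\eta$, which rules out cutoff. ∎

## References

* [ABCN] A. Ayyer, J. Bouttier, S. Corteel, F. Nunzi, *Multivariate juggling probabilities*, arXiv:1402.3752.
* [ABGS] A. Ayyer, S. Brauner, J. de Gier, A. Schilling, *q-deformations of the Tsetlin library*, arXiv:2601.21195.
* [AD] D. Aldous, P. Diaconis, *Shuffling cards and stopping times*, Amer. Math. Monthly 93 (1986).
* [AL] A. Ayyer, S. Linusson, *Reverse juggling processes*, arXiv:1706.03956.
* [AW] S. Arfaee, B. Wong, *Cutoff for q-deformed classical card shuffles in the type A Iwahori–Hecke algebra*, arXiv:2609.13570.
* [De] C. Defant, *Cutoff for the adjacent transposition shuffle on a cycle*, arXiv:2609.40076.
* [DP] A. De Masi, E. Presutti, *Mathematical Methods for Hydrodynamic Limits*, Lecture Notes in Math. 1501 (1991).
* [DR] P. Diaconis, A. Ram, *Analysis of systematic scan Metropolis algorithms using Iwahori–Hecke algebra techniques*, Michigan Math. J. 48 (2000).
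* [Ga] M. Ganapathy, *Robust mixing*, Electron. J. Probab. 12 (2007).
* [Go] S. Goel, *Analysis of top to bottom-k shuffles*, Ann. Appl. Probab. 16 (2006).
* [GY] I. Goulden, A. Yong, *Tree-like properties of cycle factorizations*, J. Combin. Theory Ser. A 98 (2002).
* [HMR] V. T. Hoang, B. Morris, P. Rogaway, *An enciphering scheme based on a card shuffle*, CRYPTO 2012.
* [Ji] Y. Jiang, *Cutoff and a Gaussian-shift profile for the Rudvalis shuffle*, arXiv:2611.01597.
* [Jo] J. Jonasson, *Biased random-to-top shuffling*, Ann. Appl. Probab. 16 (2006).
* [Kn] A. Knutson, *Randomly juggling backwards*, arXiv:1601.06391.
* [LPW] D. Levin, Y. Peres, E. Wilmer, *Markov Chains and Mixing Times*, AMS, 2009.
* [Mi] I. Mironov, *(Not so) random shuffles of RC4*, CRYPTO 2002.
* [Mo] B. Morris, *Improved mixing time bounds for the Thorp shuffle and L-reversal chain*, Ann. Probab. 37 (2009).
* [MPS] E. Mossel, Y. Peres, A. Sinclair, *Shuffling by semi-random transpositions*, FOCS 2004; arXiv:math/0404438.
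* [SZ] L. Saloff-Coste, J. Zúñiga, *Convergence of some time inhomogeneous Markov chains via spectral techniques*, Stochastic Process. Appl. 117 (2007).
* [Wa] G. Warrington, *Juggling probabilities*, Amer. Math. Monthly 112 (2005).
* [Wi] D. B. Wilson, *Mixing time of the Rudvalis shuffle*, Electron. Commun. Probab. 8 (2003).
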